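\documentclass[aps,pre,amsmath,amssymb]{revtex4}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\rf}[1]{(\ref{#1})}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\M}{\mathcal{M}}
\begin{document}

\title{TAG DIFFUSION AT ALL TIMES IN THE ASYMMETRIC EXCLUSION MODEL
ON A FINITE RING WITH PARTICLES OF ANY INTEGER SIZE}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Sliding-tag correlations of the asymmetric exclusion model are studied on a
finite ring, for particles of any integer size $S$, positive, zero or negative.
We prove a single formula that gives their variance, up to absolute constant
factors, for every size, density, bias, ring length, tag shift and time. At the
critical tag velocity it shows four successive regimes, with fluctuations
growing as $t^{1/2}$, $t^{1/4}$, $t^{1/3}$ and again $t^{1/2}$, and it locates
the crossovers. The Kardar-Parisi-Zhang (KPZ) regime $t^{1/3}$ opens precisely
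when the squared bias, multiplied by the smaller of the numbers of particles and
holes, is large. As $S\to-\infty$ this regime is delayed by a factor $S^2$ but
is not destroyed. At fixed density and bias we also obtain the exact amplitude
and the Baik-Rains limit law, with all its moments, in the whole window
$1\ll t\ll N^{3/2}$, where $N$ is the number of particles.
\end{abstract}

\maketitle

The motion of a marked particle in a lattice gas is one of the simplest probes
of the collective effects produced by a hard core. In one dimension its
fluctuations grow as $t^{1/4}$ if the hopping is symmetric \cite{harris}, and as
$t^{1/2}$ if it is biased. Majumdar and Barma \cite{maba} observed that an
anomaly is hidden in the biased case too. If the label of the observed particle
slides with a suitable velocity, the fluctuations grow with the
Kardar-Parisi-Zhang (KPZ) power $t^{1/3}$ \cite{kpz}. Ferreira and Alcaraz
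\cite{fa} asked how this depends on the range of the hard core. They simulated
rings of particles of size $S\ge0$, and also of negative size, where neighbors
may partly overtake each other. They found $t^{1/3}$ in all cases, conjectured a
formula for the critical tag velocity, and noted that the anomaly should
disappear as $S\to-\infty$.

A shift of coordinates reduces any size to $S=1$ (see \cite{sizes}), and on the
infinite lattice the exponent and the critical velocity now follow from known
theorems. Bal\'azs and Sepp\"al\"ainen \cite{bs} proved that the current
variance along the characteristic has order $t^{2/3}$. Its dependence on the
bias, at fixed density, is treated in \cite{weak}. The limit law is the
Baik-Rains distribution \cite{br,agg}, and tail bounds are given in \cite{ls}.

The simulated system is however a finite ring, where less is known. The
diffusion constant at infinite time was calculated by Derrida and Mallick
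\cite{dm}. For totally asymmetric hopping there are limit laws at times of order
$N^{3/2}$ \cite{relax} and, for flat and step initial conditions, at shorter
times \cite{sub}. Aggarwal, Corwin and Schmid \cite{acs} recently proved
convergence in law on the scale $N^{3/2}$ for any fixed bias. The full time
dependence of the tag variance was described in \cite{gmgb} by simulations and
scaling arguments. For the continuum KPZ equation on a ring, Dunlap, Gu and
Komorowski \cite{dgk} proved sharp variance bounds beyond the relaxation time
and in part of the relaxation regime.

In this paper we determine the order of the sliding-tag variance on the ring for
all values of the parameters at once. The constants in our bounds are absolute,
so the limits of large ring, weak bias and large negative size can be taken in
any order or together. We also show that the exact law of the infinite lattice
holds on the ring at all large times that are small compared with the relaxation
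time.

We consider $N\ge2$ particles of size $S\in\mathbb Z$ on a ring of $N_s$ sites,
with $N_s-SN\ge1$ holes. Their coordinates satisfy $y(n+1,t)\ge y(n,t)+S$ and
$y(n+N,t)=y(n,t)+N_s$. Time is continuous. Each particle attempts a unit step to
the right with rate $p$ and to the left with rate $q=1-p$, and the step is
accepted if it respects the constraints. By reflection we may take $p\ge q$. The
system is in its steady state, where all allowed sequences of gaps are equally
likely. We write
\begin{equation}
L=N_s-(S-1)N,\qquad \chi=N/L,\qquad \kappa=\chi(1-\chi),\qquad \gamma=p-q .
\end{equation}
For a random variable $F$ we put $\hat F=F-\av F$ and
$\|F\|_m=\av{|F|^m}^{1/m}$, where $m\ge2$ is always even. The notation
$a\lesssim b$ means $a\le Cb$ with $C$ depending at most on $m$, and $a\asymp b$
means $a\lesssim b\lesssim a$. The sliding-tag correlation for a tag shift
$k\in\mathbb Z$ is
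\begin{equation}
\sigma(k,t)=\|\hat y_{k,t}\|_2,\qquad y_{k,t}=y(k,t)-y(0,0).
\end{equation}
It is governed by three lengths,
\begin{equation}
d=\frac{\dist(k+\gamma\chi^2t,\,N\mathbb Z)}{\chi},\qquad
\ell=t^{1/2}+(\gamma^2\kappa t^2)^{1/3},\qquad
f=\frac tL\left(1+\gamma\sqrt{\kappa L}\right).
\end{equation}

Our main result is that, \emph{for all $S$, $N$, $N_s$, $p$, $k$ and $t\ge0$,}
\begin{equation}\label{main}
\sigma(k,t)^2\asymp\frac{1-\chi}{\chi}\,\bigl[\,d+\min(\chi t,\ell)+f\,\bigr].
\end{equation}
\emph{With the same uniformity, the higher moments satisfy}
\begin{equation}\label{mom}
\|\hat y_{k,t}\|_m\lesssim\sigma(k,t)+1/\chi\qquad(t\ge\chi^{-2}).
\end{equation}
\emph{Finally, fix $\chi$ and $\gamma>0$, and let $N,t\to\infty$ with
$t/N^{3/2}\to0$ and $k+\gamma\chi^2t$ bounded. Then}
\begin{equation}\label{limit}
-\frac{\chi\,\hat y_{k,t}}{(\gamma\kappa^2t)^{1/3}}\longrightarrow F_0
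\end{equation}
\emph{in law and with all moments, where $F_0$ is the Baik-Rains distribution.}
In particular $\chi^2\sigma^2/(\gamma\kappa^2t)^{2/3}$ tends to the variance of
$F_0$, which is about $1.1504$ \cite{ps}.

According to \rf{main} the critical tag velocity is $-\gamma\chi^2$, so the tag
must slide against the drift. Its modulus is $\rho v_pb_c$, where $\rho=N/N_s$,
$v_p=\gamma(1-\chi)$, and $b_c=[S/(1-\chi)+1-S]\chi$ is the value conjectured in
\cite{fa}. For any other velocity $v$ the term $d$ oscillates with period
$N/|v+\gamma\chi^2|$. This establishes, in order of magnitude, the oscillations
and the lower envelope described in \cite{gmgb}.

The regimes at the critical velocity are listed in Table I, where
\begin{equation}
t_*=(\gamma^2\kappa)^{-2},\qquad t_L=\frac{L^{3/2}}{\gamma\sqrt\kappa},\qquad
\frac{t_L}{t_*}=(\gamma^2\kappa L)^{3/2}.
\end{equation}
Within a factor two, $\kappa L$ is the smaller of the numbers of particles and
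holes. If $\gamma^2\kappa L\le1$, the second term of $\ell$ is at most
$t^{1/2}+f$ and there is no KPZ regime. When $S\to-\infty$ at fixed $N$ and
$N_s$ we have $\chi\simeq1/|S|$ and $\kappa L\to N$. The variance is then that
of free diffusion, in order of magnitude, up to $t\asymp S^2$, while
$\sigma\asymp(\gamma|S|t)^{1/3}$ between the times $S^2/\gamma^4$ and
$S^2N^{3/2}/\gamma$.

\begin{table}
\caption{Order of the sliding-tag variance when $k$ is the integer nearest to
$-\gamma\chi^2t$ and $\gamma^2\kappa L\ge1$.}
\begin{ruledtabular}
\begin{tabular}{lcc}
regime & times & $\sigma^2$\\ \hline
free & $t\le\chi^{-2}$ & $(1-\chi)\,t$\\
single file & $\chi^{-2}\le t\le t_*$ & $\chi^{-2}\kappa\,t^{1/2}$\\
KPZ & $t_*\le t\le t_L$ & $\chi^{-2}(\gamma\kappa^2t)^{2/3}$\\
finite size & $t\ge t_L$ & $\chi^{-2}\gamma\kappa^{3/2}L^{-1/2}\,t$\\
\end{tabular}
\end{ruledtabular}
\end{table}

\bigskip

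We turn to the proofs. The coordinates $z(n,t)=y(n,t)-(S-1)n-y(0,0)$ describe
$N$ particles of unit size on a ring of $L\ge3$ sites. Initially one is at the
origin and the others are uniformly distributed. We first study this model with
all $N$ particles uniformly distributed, for any $1\le N\le L-1$. Let
$\eta_x(t)$ be the occupation variables, extended periodically to $\mathbb Z$.
Label the particles in order, and let the height $J(x,t)$ be minus the largest
label at a site $\le x$, with $J(0,0)=0$. Then $J(x-1,t)-J(x,t)=\eta_x(t)$, the
height $J(x,\cdot)$ increases by one at each jump from $x$ to $x+1$, and
\begin{equation}\label{mean}
\av{J(x,t)}=\gamma'\kappa t-\chi x,\qquad \gamma'=\gamma L/(L-1).
\end{equation}
Put $c=\gamma(1-2\chi)$, $V(x,t)=\|\hat J(x,t)\|_2^2$ and
$[u]_m=u^{1/2}+u^{1/m}$. Most of the work is to show that, for $t\ge1$ and
$x\in\mathbb Z$,
\begin{equation}\label{cur}
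V(x,t)\asymp\Theta,\qquad\|\hat J(x,t)\|_m\lesssim[\Theta]_m,\qquad
\Theta=\kappa\,[\dist(x-ct,L\mathbb Z)+\ell+f].
\end{equation}
We prove the upper bounds for short, intermediate and long times, then the lower
bound, and then return to the tags. In proving \rf{cur} we may assume
$N\le L/2$, so that $\chi\asymp\kappa$, by exchanging particles with holes and
reflecting. The identity
\begin{equation}\label{fl}
f/L=(t^{1/2}/L)^2+\bigl((\gamma^2\kappa t^2)^{1/3}/L\bigr)^{3/2}
\end{equation}
shows that $f\le\ell$ when $\ell\le L$, and that $\ell\lesssim L+f$ always.

Some elementary tools will be needed. The increments of $J$ are stationary in
space and time, and the process run backwards is the same model with $p$ and $q$
exchanged. Different initial conditions are coupled by using the same Poisson
clocks on each bond. This coupling preserves any inequality $J\le J'+a$ with
$a\in\mathbb Z$. Indeed, if there is equality at $x$ and the inequality holds at
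$x\pm1$, an increase of $J(x)$ forces one of $J'(x)$, and a decrease of $J'(x)$
forces one of $J(x)$. Conditioning the initial state on the occupation of one
site is achieved by moving at most one particle, so it changes the heights by at
most one at all times.

If $|a_y|\le\alpha$ and $a_y$ vanishes outside $U\ge1$ sites, then
\begin{equation}\label{stat}
\Bigl\|\sum_ya_y\hat\eta_y\Bigr\|_m\lesssim\alpha\,[\kappa U]_m .
\end{equation}
This follows from Hoeffding's comparison of sampling without and with
replacement and from Rosenthal's inequality \cite{ineq}, applied to the
positions of the minority species. It remains true given the occupations of one
or two other sites, since this shifts the mean by $O(\alpha U/L)$ and
$\kappa L\ge1/2$. The sum $s_u$ of $\hat\eta$ over $u\le L$ consecutive sites
has variance $\kappa u(L-u)/(L-1)$, and $s_u/(L-u)$ is a martingale in $u<L$. By
Doob's inequality and $s_L=0$, the bound $[\kappa U]_m$ therefore also holds for
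$W(U)=\max|\sum_{y\in I}\hat\eta_y|$, where $I$ runs over the intervals
$(x,x+u]$ and $(x-u,x]$ with $x$ fixed and $0\le u\le U$. Allowing all lengths,
we get
\begin{equation}\label{R}
R(\theta):=\sup_I\Bigl(\Bigl|\sum_{y\in I}\hat\eta_y\Bigr|-\theta|I|\Bigr),
\qquad \|R(\theta)\|_m\lesssim[\kappa U]_m\quad\mbox{if }
\theta U\gtrsim1+\sqrt{\kappa U},
\end{equation}
because $R^m\le W(U)^m+\sum_{i\ge1}W(2^iU)^{4m}/(2^{i-1}\theta U)^{3m}$.

Next let $\zeta$ be a uniform configuration of $N-1$ particles and $y,z$ two
distinct uniformly chosen holes of it. Let $\zeta^y,\zeta^z$ be obtained by
adding a particle at $y$ or at $z$. Any function $F$ of the $N$-particle
configuration satisfies
\begin{equation}\label{move}
\|\hat F\|_m\lesssim\sqrt N\,\|F(\zeta^y)-F(\zeta^z)\|_m .
\end{equation}
To see this, put the sites in a random order $x_1,\dots,x_L$, occupy the first
$N$, and reveal them one by one. The $i$th martingale difference $d_i$ of $F$ is
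a conditional mean of the change of $F$ when $x_i$ is exchanged with a uniformly
chosen $x_j$, $j\ge i$. The exchange either leaves the configuration unchanged
or moves one particle. Burkholder's inequality
$\|\sum d_i\|_m^2\lesssim\sum\|d_i\|_m^2$ \cite{ineq} gives \rf{move}.

The total displacement $Y(t)=\sum_{y=1}^L[J(y,t)-J(y,0)]$ will be treated
separately from the shape of the interface. Let $\omega(y)=1-y/L$ for
$1\le y\le L$, extended periodically. Summation by parts gives
\begin{equation}\label{split}
\hat J(x,t)=\frac{\hat Y(t)}L+G,\qquad
G=\sum_{y=1}^L\bigl[\omega(y-x)\eta_y(t)-\omega(y)\eta_y(0)\bigr].
\end{equation}
Since $\hat Y/L$ is the average of the translates of $\hat J(x,t)$, we have
$\|\hat Y(t)\|_m\le L\|\hat J(x,t)\|_m$ for every $x$. With $t_i=2^it_0$ and
$\psi_i(\eta)=\av{\hat Y(t_i)\mid\eta(0)=\eta}$ we also have the following
dyadic form of an inequality of Peligrad, Utev and Wu \cite{puw}:
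\begin{equation}\label{dyad}
\frac{\|\hat Y(t_n)\|_m}{\sqrt{t_n}}\lesssim
\frac{\|\hat Y(t_0)\|_m}{\sqrt{t_0}}+\sum_{i=1}^n\frac{\|\psi_i\|_m}{\sqrt{t_i}} .
\end{equation}
In fact, let $\Sigma_i=\sum_{0\le j<2^{n-i}}\psi_i(\eta(jt_i))$. Then
$\hat Y(t_n)-\Sigma_0$ is a sum of $2^n$ martingale differences of norm at most
$2\|\hat Y(t_0)\|_m$, and $\Sigma_i-\Sigma_{i+1}$ is a sum of $2^{n-i-1}$
martingale differences of norm at most $2\|\psi_i\|_m$. Burkholder's inequality
applies to each sum.

\bigskip

We consider first the times $1\le t\le t_*$, where $\ell\asymp\sqrt t$ and the
nonlinearity is a perturbation. We use forward and backward martingales and a
block replacement, in the manner of \cite{fb}. Let
$\iota_z=(\eta_z-\eta_{z+1})^2$. The height $J(z,\cdot)$ is a martingale $M_z$
plus the time integral of
\begin{equation}\label{drift}
\tfrac12(\eta_z-\eta_{z+1})+\tfrac\gamma2\iota_z
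=\gamma\kappa+\tfrac12(\hat\eta_z-\hat\eta_{z+1})
+\tfrac c2(\hat\eta_z+\hat\eta_{z+1})-\gamma\hat\eta_z\hat\eta_{z+1}.
\end{equation}
For weights $a_z(r,\eta)$ that do not involve $\eta_z,\eta_{z+1}$, let
$\M[a]=\sum_z\int_0^ta_z\,dM_z$, and let $\M^*[a]$ be the same martingale for
the reversed process. The jumps and the terms $\gamma\iota_z/2$ enter the two
with opposite signs, so
\begin{equation}\label{fbm}
\int_0^t\sum_za_z(\eta_z-\eta_{z+1})\,dr=-\M[a]-\M^*[a].
\end{equation}
Suppose that at each time the weights vanish outside a given set of $O(U)$
bonds, and that their $2m$-norms, given $\eta_z,\eta_{z+1}$, are at most
$\alpha$. Then for $t\ge1$
\begin{equation}\label{mart}
\|\M[a]\|_m+\|\M^*[a]\|_m\lesssim\alpha\sqrt t\,[\kappa U]_m .
\end{equation}
Indeed the Burkholder-Rosenthal inequality \cite{ineq} bounds the $m$th moments
by a constant times
$\av{(\int\sum a_z^2\iota_z)^{m/2}}+\av{\int\sum a_z^m\iota_z}$. H\"older's
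inequality gives
$(\sum a_z^2\iota_z)^{m/2}\le(\sum\iota_z)^{m/2-1}\sum a_z^m\iota_z$. Condition
each term of the last sum on the event $\iota_z=1$, of probability $O(\kappa)$,
and bound $\sum\iota_z$ by twice a particle number. The Schwarz inequality and
\rf{stat} then bound the mean by $C\alpha^m\kappa U(1+\kappa U)^{m/2-1}$, and
\rf{mart} follows.

Fix a smooth probability density $\phi$ supported in $[-1,1]$. For real $b$ and
an integer $1\le w\le L/10$ define
\[
g_y(r)=\frac1w\int_y^{y+1}\phi\Bigl(\frac{v-b-cr}w\Bigr)dv,\qquad
H(r)=\sum_yg_y(r)\hat J(y,r).
\]
After summation by parts, the derivative of $g$ and the linear terms of
\rf{drift} contribute to the drift of $H$ the sum of $\hat\eta_y$ with
coefficients
\[
\tfrac12(g_y-g_{y-1})+c\Bigl[\tfrac12(g_y+g_{y-1})
-\frac1w\phi\Bigl(\frac{y-b-cr}w\Bigr)\Bigr]=O(w^{-2}).
\]
For the quadratic term let $B_y^-$ and $B_y^+$ be the averages of $\hat\eta$
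over $(y-w,y]$ and $(y,y+w]$. Telescoping gives
\begin{equation}\label{block}
\begin{split}
&\sum_yg_y(\hat\eta_y\hat\eta_{y+1}-B_y^-B_y^+)=\sum_za_z(\eta_z-\eta_{z+1}),\\
&a_z=\sum_{j=1}^{w-1}\Bigl(1-\frac jw\Bigr)
\bigl(g_{z-j}\hat\eta_{z-j}-g_{z+j}B^+_{z+j}\bigr).
\end{split}
\end{equation}
These weights do not involve $\eta_z,\eta_{z+1}$. By \rf{stat} they have
$\alpha\lesssim[\kappa w]_{2m}/w$, and
$\|B_y^-B_y^+\|_m\lesssim[\kappa w]_{2m}^2/w^2$. With
$\beta=\gamma^2\kappa w$, equations \rf{stat}, \rf{fbm} and \rf{mart} yield
\begin{equation}\label{lin}
\|H(t)-H(0)-\M[g]\|_m\lesssim[\kappa w]_m
\Bigl(\frac t{w^2}(1+\sqrt\beta)+\frac{\sqrt t}w[\beta]_{2m}\Bigr).
\end{equation}

Take $b=0$ and $w=\lceil\sqrt t\rceil$, so that $\beta\le2$. For
$1\le t\le t_*$, $\sqrt t\le L/20$ and $|x-ct|\le1$ we obtain
\begin{equation}\label{ew}
\|\hat J(x,t)\|_m\lesssim[\kappa\sqrt t]_m,\qquad
\|\hat Y(t)\|_m\lesssim\sqrt{\kappa Lt}.
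\end{equation}
The first bound follows from \rf{mart} and \rf{lin}, since \rf{stat} applies to
$H(0)$ and to $H(t)-\hat J(x,t)$. For the second we repeat the calculation with
$g=1$ on the whole ring. The linear terms vanish, and by \rf{mart} with $U=L$
the martingales contribute $O(\sqrt{\kappa Lt})$. Adding a particle changes
$Q=\sum_yB_y^-B_y^+$ by a linear form in $O(w)$ other sites, with coefficients
$O(1/w)$. Hence \rf{move} gives
$\gamma t\|\hat Q\|_m\lesssim\gamma t\sqrt N[\kappa w]_m/w
\lesssim\sqrt{\kappa Lt}$.

\bigskip

We now come to the KPZ regime. Fix $L$, $\gamma$, $m$ and
$\varepsilon\le1/20$. Let $\Gamma$ be the supremum of
$\|\hat J(x,t)\|_m/[\kappa\ell]_m$ over all $1\le N\le L-1$ and all $t\ge1$ and
$x$ with $\ell\le\varepsilon L$ and $|x-ct|\le1$. It is finite because the
system and the times are bounded. We shall prove
\begin{equation}\label{boot}
\Gamma\le C\sqrt{1+\Gamma}+C\sqrt\varepsilon\,(1+\Gamma),
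\end{equation}
with $C$ depending only on $m$. By \rf{ew} only $t>t_*$ needs attention. There
the quantities $h=\sqrt{\kappa\ell}$ and $\delta_0=\sqrt{\kappa/\ell}$ satisfy
\begin{equation}\label{scales}
h\ge\gamma^{-1}(t/t_*)^{1/4},\qquad \delta_0\ell=h,\qquad
\delta_0h=\kappa,\qquad \ell/3\le\gamma t\delta_0\le\ell .
\end{equation}

Give the sites the colors $1,\dots,L$ in uniformly random order. Two neighboring
colors are exchanged with rate $p$ if the smaller is on the left, and with rate
$q$ otherwise. The colors $\le n$ form a stationary system of $n$ particles,
with height $J_n$. Let $X$ be the displacement of color $N$ up to time $t$,
counted with windings. We bound $X$ by adapting to the ring the comparison of
two densities due to Bal\'azs and Sepp\"al\"ainen \cite{bs}.

Take $j=\lfloor\delta_0L/2\rfloor$ and $\delta=j/L$. Then $2\le j\le N/2$ and
$\delta\asymp\delta_0$. For $|n-N|\le j$ the value of $\kappa$ changes by at
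most a factor two, and $ct$ changes by $O(\ell)$. Cutting the time into four
equal parts brings each part within the range that defines $\Gamma$. Together
with \rf{stat} this gives
\begin{equation}\label{near}
\|\hat J_n(x,t)\|_m\lesssim(1+\Gamma)h\qquad(|n-N|\le j,\ |x-ct|\le1).
\end{equation}

By translation invariance we may start color $N$ at the origin. Call the
particles of colors $N-j+1,\dots,N$ discrepancies, and number them in spatial
order, with number $0$ initially at the origin. Then
$D(x)=J_N(x,t)-J_{N-j}(x,t)$ is minus the largest number at a site $\le x$. If
$\lambda$ is the number carried by color $N$ at time $t$, then $D(X)=-\lambda$.
Exchanges between discrepancies affect neither $J_N$ nor $J_{N-j}$. Given these
two processes, $\lambda$ therefore steps down with rate $p$ and up with rate
$q$, whenever the two discrepancies concerned are adjacent. The conditional
probability $P_i$ of $\lambda\ge i$ obeys
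$\dot P_i=u_i(t)[q(P_{i-1}-P_i)-p(P_i-P_{i+1})]$ with $u_i\in\{0,1\}$. Since
$(q/p)^i$ is a stationary solution, the maximum principle gives \cite{bs}
\begin{equation}\label{label}
\Pr(\lambda\ge i)\le(q/p)^i\le e^{-\gamma i}\qquad(i\ge1).
\end{equation}
The argument works for any initial configuration. For the smallest color among
the discrepancies it gives the same bound for $-\lambda$.

An interval $I$ adjacent to $x$ contains at least $\delta|I|/2-R-R'$
discrepancies, where $R,R'$ are the variables \rf{R} of the two systems with
$\theta=\delta/4$. Taking $U=\ell$ in \rf{R} shows that their norms are $O(h)$.
If $X>x$, the interval $(x,X]$ contains $D(x)+\lambda$ discrepancies. Therefore
\[
\tfrac12\delta\,(X-x)^+\le|D(x)|+\lambda^++R+R' .
\]
By \rf{mean}, $\av{D(x)}=\delta[\gamma't(1-2\chi+\delta)-x]+O(1)=O(h)$, where
$O(1)$ accounts for the conditioning at the origin. By \rf{near}, \rf{label} and
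$1/\gamma\le h$, the right side has norm $O((1+\Gamma)h)$. The variable
$(x-X)^+$ is bounded in the same way, using the colors $N,\dots,N+j-1$ as
discrepancies and $-\lambda$ in place of $\lambda$. Since $h/\delta\asymp\ell$,
\begin{equation}\label{X}
\|X-ct\|_m\lesssim(1+\Gamma)\ell .
\end{equation}

We use \rf{X} to bound both terms of \rf{split}. Adding a particle at a hole $y$
of $\zeta$ changes $Y$ by the displacement $X^y$ of the resulting discrepancy,
which has the law of $X$. Write $t=t_n$ with $t_*/2<t_0\le t_*$. Equations
\rf{move} and \rf{X} give
$\|\psi_i\|_m\lesssim\sqrt{\kappa L}\,(1+\Gamma)\ell(t_i)$ for $i\ge1$. As
$\ell(t_i)\asymp(\gamma^2\kappa t_i^2)^{1/3}$, the resulting series in \rf{dyad}
is dominated by its last term. Using \rf{ew} at time $t_0$, we get
\begin{equation}\label{Yb}
\|\hat Y(t)\|_m/L\lesssim(1+\Gamma)\,\ell\sqrt{\kappa/L}
\le\sqrt\varepsilon\,(1+\Gamma)h .
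\end{equation}

For $G$ we integrate by parts at fixed particle number. (Integration by parts
was used to bound higher moments of polymer free energies in \cite{ns}.) Write
$G=G_1-G_0$ with $G_0=\sum\omega(y)\hat\eta_y(0)$. Time reversal combined with
the reflection $y\to x+1-y$ preserves the law of the process and sends
$(G_0,G_1)$ to $(-G_1,-G_0)$. Thus $\av{G^m}=-2\av{G^{m-1}G_0}$. Given
$\zeta^y$, the mean of $\omega(y)-\omega(z)$ is $G_0/(\kappa L)$. Since $y$ and
$z$ are exchangeable,
\[
\av{G^m}=-\kappa L\,\bigl\langle
[G(\zeta^y)^{m-1}-G(\zeta^z)^{m-1}]\,[\omega(y)-\omega(z)]\bigr\rangle ,
\]
where the argument of $G$ is the initial configuration and all systems use the
same clocks. At a hole $y$ of $\zeta$ put
$e_y=G(\zeta^y)-G(\zeta)=\omega(y+X^y-x)-\omega(y)$, and put $e_y=0$ elsewhere.
We have $|e_y|\le1$, and $\zeta$ has at least $L/2$ holes. H\"older's inequality
then gives
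\[
\av{G^m}\lesssim\kappa\,(\|G\|_m+2)^{m-2}\sum_{|y|\le L/2}\|e_y\|_{m/2}.
\]
For $|y|\le L/2$ the jump of $\omega$ can be crossed only if $|X^y-x|\ge|y|$,
and otherwise $|e_y|=|X^y-x|/L$. With $\Lambda=\|X-x\|_m$, Markov's inequality
gives $\|e_y\|_{m/2}\le\Lambda/L+\min(1,\Lambda^2/y^2)$, whose sum is
$O(1+\Lambda)$. Hence
\[
\|G\|_m^2\lesssim1+\kappa\Lambda\lesssim(1+\Gamma)h^2 .
\]
This and \rf{Yb} prove \rf{boot}. Choosing $\varepsilon$ small, depending only
on $m$, we conclude that $\Gamma\lesssim1$.

The times with $\ell>\varepsilon L$ are easier. Couple the system to one with an
independent uniform initial state. The largest difference of the heights never
increases, so \rf{stat} and the bound on $W(L)$ give, at all times,
\begin{equation}\label{psi}
\|\psi_i\|_m\lesssim L\sqrt{\kappa L},\qquad\|G\|_m\lesssim\sqrt{\kappa L}.
\end{equation}
Define $\bar t$ by $\ell(\bar t)=\varepsilon L$, and write $t=t_n$ with
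$\bar t/2<t_0\le\bar t$. Then $\|\hat Y(t_0)\|_m\lesssim L\sqrt{\kappa L}$. For
$t_0\ge1$ this follows from $\Gamma\lesssim1$, and for $t_0<1$ it is trivial
because $L\le3/\varepsilon$. By \rf{fl} we have $f(\bar t)\asymp L$, so
\rf{dyad} gives
$\|\hat Y(t)\|_m/L\lesssim\sqrt{\kappa Lt/\bar t}\asymp\sqrt{\kappa f}$.
Finally, $\hat J$ is periodic in $x$, and \rf{stat} bounds the effect of moving
$x$ away from $ct$. The upper bounds in \rf{cur} are proved.

\bigskip

For the lower bound we show first that $V(x,t)\gtrsim\kappa(\ell+f)$, for all
$x$, in three ranges of $t\ge1$:
\[
\mbox{(a) } t\le\varepsilon_1t_*,\ \ell\le\varepsilon_1L;\qquad
\mbox{(b) } t\ge t_*/\varepsilon_1,\ \ell\le\varepsilon_1L;\qquad
\mbox{(c) } f\ge L/\varepsilon_1 .
\]
Here $\varepsilon_1$ is a small absolute constant, chosen after all the others.

In range (a) use \rf{lin} with $m=2$, $b=x-ct$ and $w=\lceil K\sqrt t\rceil$. We
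have $\|\M[g]\|_2^2\ge\kappa t/(2w+2)$. If $K$ is large and $\varepsilon_1$
small, the error in \rf{lin} is at most $\|\M[g]\|_2/2$. The average
$\sum_yg_y(t)[\hat J(y,t)-\hat J(y-x,0)]$ has norm at most $\sqrt{V(x,t)}$. It
differs from $H(t)-H(0)$ by a function of $\eta(0)$, which is orthogonal to
$\M[g]$. Thus $V\ge\|\M[g]\|_2^2/4\gtrsim\kappa\sqrt t$.

In range (b) reduce $x$ modulo $L$ so that $|x-ct|\le L/2$. The variance of
$s_u$, the upper bound in \rf{cur} and the triangle inequality give
\begin{equation}\label{tri}
\sqrt{V(x,t)}\ge\sqrt{\kappa\dist(x-ct,L\mathbb Z)/2}-C\sqrt{\kappa(\ell+f)}
\end{equation}
for all $t\ge1$. We may therefore assume $|x-ct|\le K_1\ell$, with $K_1$
absolute. As in \cite{bs} we lower the density in a window, but here the
particle number must be kept fixed. Take a large constant $K$, and put
$j+1=\lceil K\delta_0L\rceil$, $\delta=(j+1)/L$, $w=\lceil C_1K\ell\rceil$ and
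$I=(-w,0]$. By \rf{scales}, $j+1\le N/2$ and $w\le L/4$ when $\varepsilon_1$ is
small. Form a configuration $\xi$ by placing $N-j$ particles uniformly on the
ring, and then $j$ extra particles uniformly on the empty sites outside $I$.

If the leftmost site of $I$ is empty, move there one of the first $N-j$
particles, chosen at random. This changes the heights by at most one. Give the
particle on that site the color $N-j$, the extra particles larger colors, and
the others smaller colors. By \rf{X} its displacement differs from $ct$ by
$O(K\ell)$ in norm. For a suitable absolute $C_1$ it thus ends at a site $\le x$
with probability at least $7/8$. Regard it and the extra particles as the
discrepancies. It starts with number $0$, so on that event
$J^\xi(x,t)\le J_{N-j-1}(x,t)-\lambda+1$, where the second system is
conditioned at one site. By \rf{mean} and \rf{scales}, for large $K$,
\[
\av{J_N(x,t)}-\av{J_{N-j-1}(x,t)}
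=\delta[\gamma't(1-2\chi+\delta)-x]+O(1)\ge K^2h/4 .
\]
The fluctuations of $J_{N-j-1}(x,t)$ are $O(\sqrt K\,h)$, and $-\lambda$ obeys
\rf{label}. For large $K$ we conclude that $J^\xi(x,t)\le\av{J_N(x,t)}-h$ with
probability at least $3/4$.

Given the number $u$ of particles in $I$, the configuration $\xi$ is uniform.
Its density with respect to the steady state is then a ratio of hypergeometric
probabilities,
\[
\prod_{i=0}^{j-1}\frac{1-u/(N-i)}{1-(w-u)/(L-N+i+1)}
\le\Bigl[\frac{1-u/N}{1-(w-u)/(L-N)}\Bigr]^j
\le\exp\frac{2\delta(\chi w-u)^+}{\kappa}.
\]
By Chebyshev's inequality,
$\chi w-u\le\delta w+2\sqrt{\chi w}\lesssim K^2h$ with probability at least
$3/4$ under $\xi$. On this event the density is at most $e^{CK^3}$, because
$\delta_0h=\kappa$. In the steady state we therefore have
$\Pr(\hat J(x,t)\le-h)\ge e^{-CK^3}/2$, and $V\gtrsim h^2=\kappa\ell$.

In range (c) we use the exact result of Derrida and Mallick \cite{dm},
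\[
\Delta=\lim_{t\to\infty}\frac{\|\hat Y(t)\|_2^2}t
=\frac{2L}{L-1}\sum_{r=1}^{N}r^2\,\gamma\frac{p^r+q^r}{p^r-q^r}\,
\frac{\binom L{N+r}\binom L{N-r}}{\binom LN^2},
\]
understood as a limit when $\gamma=0$. The factor $\gamma(p^r+q^r)/(p^r-q^r)$ is
at least $\max(\gamma,1/r)$. The ratio of binomials is at least
$\exp[-2r^2/(N-r+1)]\ge e^{-4}$ for $r\le\sqrt N$. Hence
$\Delta\gtrsim N+\gamma N^{3/2}$, that is, $\Delta t/L^2\gtrsim\kappa f$. Now
take $t_0=t$ and $n\to\infty$ in \rf{dyad}, and use \rf{psi}. The result is
\[
\sqrt{\kappa f}\lesssim\|\hat Y(t)\|_2/L+\sqrt{\kappa L}
\le\sqrt{V(x,t)}+\sqrt{\kappa L},
\]
and the last term can be absorbed in range (c).

By \rf{fl}, every $t\ge1$ has a multiple $it$ in one of the three ranges, with
$i$ a positive integer bounded by an absolute constant. Stationarity of the
increments gives $V(ix,it)\le i^2V(x,t)$. So $V\gtrsim\kappa(\ell+f)$ for all
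$t\ge1$, and with \rf{tri} the proof of \rf{cur} is complete.

\bigskip

We now return to the tags, at any density. The mean of $z(k,t)$ is
$\mu=k/\chi+\gamma'(1-\chi)t$. Let $x$ be an integer nearest to $\mu$, and put
$Z=z(k,t)-x$ and $T=k+J(x,t)$. Then $\dist(x-ct,L\mathbb Z)=d+O(1+t/L)$, so
$\Theta\asymp\kappa(d+\ell+f)$ for $t\ge1$. The variable $T$ counts, with sign,
the particles between $x$ and $x+Z$. Thus $T-\chi Z$ is, up to sign, the sum of
$\hat\eta$ over that interval, and
\begin{equation}\label{inv}
|T-\chi Z|\le\tfrac12\chi|Z|+R(\chi/2).
\end{equation}
By \rf{R} with $U=1/\chi$, $\|R(\chi/2)\|_m\lesssim[1-\chi]_m$. Removing the
condition that the origin is initially occupied changes $T$ and $R$ by at most
two, and only on an event of probability $1-\chi$. Both $Z$ and the
unconditioned $T$ are integers whose means have modulus at most $1/2$, so their
second moments lie between their variances and twice their variances. Equations
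\rf{cur} and \rf{inv} now give, for $t\ge1$,
\begin{equation}\label{transfer}
\chi^2\sigma^2+(1-\chi)\asymp\Theta+(1-\chi),\qquad
\chi\|\hat y_{k,t}\|_m\lesssim\sqrt\Theta+1 .
\end{equation}
This proves \rf{mom}.

Put $\tau=\chi^2t$. For $\tau\ge1$ we have $\ell\le2\chi t$ and
$\Theta\ge(1-\chi)\sqrt\tau$. Then \rf{transfer} gives the upper bound in
\rf{main}. It gives the lower bound whenever $\Theta/(1-\chi)$ exceeds a large
constant, and in particular for large $\tau$. Since
$\sigma(ik,it)\le i\sigma(k,t)$, it follows that
\begin{equation}\label{floor}
\chi^2\sigma(k,t)^2\gtrsim1-\chi\qquad(\tau\ge\tau_0)
\end{equation}
for any fixed $\tau_0>0$, with a constant depending on $\tau_0$. This completes
\rf{main} for $\tau\ge1$.

For $\tau\le1$ we have $f\lesssim\chi t\le\ell$, and \rf{main} reduces to
\begin{equation}\label{short}
\chi^2\sigma(k,t)^2\asymp(1-\chi)[\dist(k,N\mathbb Z)+\tau].
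\end{equation}
The variance is periodic in $k$, and the uniform distribution of the gaps gives
$\chi^2\sigma(k,0)^2=(1-\chi)k(N-k)/(N+1)$ for $0\le k\le N$. Also
$|\sigma(k,t)-\sigma(k,0)|\le\sigma(0,t)$. The position $z=z(0,t)$ is a
martingale of variance $(1-\chi)tL/(L-1)$ plus the time integral of
$\gamma-p\eta_{z+1}+q\eta_{z-1}$. Replace $\eta_{z\pm1}$ by the average over the
$w=\lceil\sqrt t\rceil\le L-1$ nearest sites on that side. The difference is a
sum of gradients, with weights at most one, on $w-1$ bonds that do not touch the
tagged particle. The identity \rf{fbm} applies to it, since the system seen from
that particle is stationary. The integral therefore has variance at most
$C\kappa[t(w-1)+t^2/w]\lesssim(1-\chi)t\sqrt\tau$. Hence
$\sigma(0,t)^2\lesssim(1-\chi)t$ for $\tau\le1$, and
$\sigma(0,t)^2\asymp(1-\chi)t$ for $\tau\le\tau_0$, if $\tau_0$ is a small
absolute constant. These facts prove \rf{short} for $\tau\le\tau_0$ and, with
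\rf{floor}, for $\tau_0\le\tau\le1$. The formula \rf{main} is established.

\bigskip

It remains to prove \rf{limit}. From here on the constants may depend on $\chi$
and $\gamma$. Let $J^0$ be the height on the infinite lattice with Bernoulli
initial state of density $\chi$, and let $x=\lfloor ct\rfloor$. Aggarwal's
theorem \cite{agg} states that $-\hat J^0(x,t)/(\gamma\kappa^2t)^{1/3}$
converges in law to $F_0$. We shall couple $J^0$ to the height $J$ of the ring.
Let $A\to\infty$ so slowly that $w=\lceil A^4t^{2/3}\rceil=o(L)$, and put
$\delta=t^{-1/3}/A$. Let $J^\pm$ be the heights of Bernoulli systems of
densities $\chi\pm\delta$, coupled to $J^0$ so that the three configurations are
ordered.

The upper bounds \rf{cur} pass to the infinite lattice by Fatou's lemma, on
letting the length of an auxiliary ring diverge at fixed time. On such a ring
color $n$ starts at a uniform site, so its displacement $X_n$ satisfies
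$\av{|J_n(x,t)-J_{n-1}(x,t)|}=\av{|X_n-x|}/L$. Summing over $n$, using \rf{X}
(with the particle-hole symmetry if $n>L/2$) and taking the same limit, we get
\begin{equation}\label{close}
\av{|J^\pm(x,t)-J^0(x,t)|}\lesssim\delta t^{2/3}=t^{1/3}/A .
\end{equation}

Let $J^s$ be the height, with the same clocks, that starts from
$\min(J^+,J^-)$. Then
\begin{equation}\label{shock}
\min(J^+,J^-)-n_0(t)\le J^s\le\min(J^+,J^-),
\end{equation}
where $n_0(t)$ is bounded in probability. The right inequality is the
preservation of order. The left one is the blocking-measure argument of
\cite{rez}. Number the discrepancies between the systems $\pm$ in order, and
mark those that belong to the system $s$. Initially these are the numbers
$\ge1$. Given $J^\pm$, the marks perform an exclusion process on the numbers,
with rates $p,q$ and with bonds that are switched on and off. The blocking
measure \cite{lig} on the configurations reachable from the initial step is
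reversible for each bond, so it remains stationary. By preservation of order,
the number $n_0(t)$ of marks on numbers $\le0$ is stochastically smaller than
under that measure, where it is finite. The difference $J^--J^s$ counts the
marks at sites $\le x$, so it is at most $(J^--J^+)^++n_0(t)$. This proves
\rf{shock}.

Let the ring share the clocks of the infinite lattice inside the moving window
$|y-\lfloor cr\rfloor|\le w$, $0\le r\le t$. Its initial state can be chosen to
agree with that of $J^0$ in the window with probability $1-O(w/L)$ \cite{df},
and then $J\ge J^s$ there at time zero. Along either edge of the window, the
increments of $\hat J$ and $\hat J^\pm$ between integer times $r\ne r'$ have
$4$-norm $O(|r-r'|^{1/3})$, by \rf{cur}. Decomposing into dyadic intervals
bounds the norm of their maximum by
$C\sum_{2^i\le t}(t/2^i)^{1/4}2^{i/3}\lesssim t^{1/3}$. The variations between
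integer times are bounded by Poisson variables and add $O(t^{1/4})$. Including
the initial values, which are $O(\sqrt w)$, the three centered heights are
$O(A^2t^{1/3})$ in probability, uniformly along the edges. On the other hand
\[
\av{J^\pm(y,r)}=\gamma\kappa r-\chi y\mp\delta(y-cr)-\gamma\delta^2r,
\qquad\delta w\ge A^3t^{1/3}.
\]
With probability tending to one we thus have $J\ge J^+\ge J^s$ all along the
right edge, and $J\ge J^-\ge J^s$ all along the left edge. The common clocks
then preserve $J\ge J^s$ inside the window.

By \rf{close} and \rf{shock}, the negative part of $[J(x,t)-J^0(x,t)]/t^{1/3}$
tends to zero in probability. This variable has bounded second moment, and its
mean is $O(t^{2/3}/L)\to0$, so it tends to zero in mean absolute value. The
height on the ring therefore has the limit law $F_0$. The site used in \rf{inv}
differs from $ct$ by $O(1+t/L)=o(t^{1/3})$. Moreover $Z=O(t^{1/3})$ in
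probability, so the bound on $W$ shows that $T-\chi Z=O(t^{1/6})$ in
probability. This proves the convergence in law in \rf{limit}, and \rf{main} and
\rf{mom} give the convergence of all moments.

In conclusion, the single expression \rf{main} gives the order of the
sliding-tag variance on any ring, for any size of the particles and at any time.
The size enters only through $L$. The same shift of coordinates extends the
results to particles with fixed individual sizes $S_1,\dots,S_N$, with
$L=N_s-\sum_n(S_n-1)$. Relaxing the ordering of the particles postpones the KPZ
regime, and whether that regime exists is decided by $\gamma^2\kappa L$ alone.
We have not calculated the exact crossover functions between the regimes of
Table I. The bounds \rf{cur} do imply that the limit laws of the stationary
height on the scale $t\asymp L^{3/2}$ \cite{relax,acs} hold together with all
their moments.

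\end{document}
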